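\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BV}{\mathbb V}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CH}{\mathcal H}
\newcommand{\CN}{\mathcal N}
\newcommand{\CU}{\mathcal U}
\newcommand{\Fa}{\mathfrak a}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\eu}{\mathrm{eu}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
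\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Poles of Eisenstein Series and Zeros of $L$-functions]
{Poles of Eisenstein Series and Zeros of Tensor Product $L$-functions of Classical Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11F70, 22E55; Secondary 11F67, 55N91}
\keywords{Poles of Eisenstein Series, Tensor Product $L$-functions, Orders of Vanishing, Null Cones}

\begin{abstract}
We determine the exact order of the pole, at every point of the positive chamber, of the Eisenstein series on a quasi-split classical group induced from generic isobaric representations and a cuspidal representation with generic Arthur parameter. The order is the excess dimension of an intersection of quadrics, whose variables come from the zeros, and whose equations come from the poles, of tensor product $L$-functions. In particular, let $\tau$ be cuspidal of the appropriate parity and let $r$ be the order of $L(s,\tau\times\sigma)$ at $s=\frac12$. The series induced from $k$ copies of $\tau$ and from $\sigma$ has a pole at $s=\frac12$ if and only if $k>\lceil r/2\rceil$, and the order is then $n(n+1)/2$ with $n=k-\lceil r/2\rceil$. This extends the classical criterion for nonvanishing of the central value to all orders of vanishing.
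\end{abstract}

\maketitle

\section{Introduction}

Let $G_0$ be a quasi-split special orthogonal, symplectic or unitary group over a number field $F$, with ring of adeles $\BA$. In the unitary case $E$ denotes the associated quadratic extension, and otherwise $E=F$. Let $\sigma$ be an irreducible cuspidal automorphic representation of $G_0(\BA)$ with generic global Arthur parameter; it need not have a Whittaker model. Consider an isobaric sum
\begin{equation}\label{tau}
\tau=\tau_1^{\boxplus k_1}\boxplus\cdots\boxplus\tau_m^{\boxplus k_m}
\end{equation}
of distinct unitary cuspidal representations $\tau_i$ of general linear groups over $E$, with arbitrary multiplicities. Jiang and Zhang (\cite{JZ14}) showed, for orthogonal and unitary groups, that the Bessel periods of the Eisenstein series $E(\phi_{\tau\otimes\sigma},s)$ induced from $\tau|\cdot|^s\otimes\sigma$ represent products of tensor product $L$-functions. One of their motivations was the simultaneous behavior of such $L$-functions at $s=\frac12$.

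For cuspidal $\tau$, the link between this Eisenstein series and the central point is classical. There is a pole at $s=\frac12$ exactly when a certain second $L$-function $L(s,\tau,\rho)$ has a pole at $s=1$ and $L(\frac12,\tau\times\sigma)\neq0$. This criterion is the starting point of the work on the Gan--Gross--Prasad conjecture in \cite{GJR04} and \cite{JZ20}. It does not distinguish one positive order of vanishing from another.

We show that the isobaric series detect the orders themselves. Theorem \ref{max} expresses the order of the pole at $s=\frac12$ in terms of the $k_i$ and the integers
$$
r_i=\ord_{s=\frac12}L(s,\tau_i\times\sigma).
$$
For instance, if $\tau=\tau_1^{\boxplus k}$, if $L(s,\tau_1,\rho)$ has a pole at $s=1$, and if $r=r_1$, then the order is
\begin{equation}\label{tri}
\frac{n(n+1)}2,\qquad n=\max\{0,\,k-\lceil r/2\rceil\}.
\end{equation}
So a pole always appears for $k$ large. The first $k$ for which it appears, together with the root number, determines $r$.

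The number \eqref{tri} has a geometric meaning. In a nondegenerate quadratic space of dimension $r$, the $k$-tuples of vectors with zero Gram matrix are cut out by $k(k+1)/2$ equations, and \eqref{tri} is the amount by which their codimension falls short of $k(k+1)/2$. The Eisenstein series thus behaves as though the zero at the center were carried by a nondegenerate quadratic space of dimension $r$. In the motivic case such a space is predicted by the conjectures of Birch--Swinnerton-Dyer and Beilinson--Bloch, but no algebraicity is assumed here.

The main result, Theorem \ref{main}, proves this principle for every parabolic subgroup and every point of the positive chamber. At a general point, zeros anywhere in the critical strip may take part. We attach to the point a quadratic map $\mu:V_1\to V_2$, where $V_1$ is built from zeros and $V_2$ from poles of $L$-functions, and prove that along every dominant direction
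\begin{equation}\label{excess}
\text{order of the pole}=\dim V_2-\codim_{V_1}\mu^{-1}(0).
\end{equation}
Neither the Riemann hypothesis nor the Ramanujan conjecture is used, and the ramification is arbitrary.

The difficulty is that many terms of the constant term share one exponent, so that their poles cancel, while the zeros of the $L$-functions pass through the same point. For inducing data in the discrete spectrum, such cancellations were studied by M{\oe}glin and Waldspurger (\cite{MW89}), Jiang, Liu and Zhang (\cite{JLZ13}), Hanzer and Mui\'c (\cite{HM15}) and Hegde (\cite{He24}). The effect of central zeros on the residual spectrum of classical groups was studied by M{\oe}glin (\cite{M08}). We know of no formula in the literature for the order of a pole in terms of arbitrary orders of vanishing.

Several ideas in the proof come from elsewhere. Reading constant terms through equivariant localization on the dual side is due to Schiffmann and Vasserot (\cite{SV12}) and to Kazhdan and Okounkov (\cite{KO22}). Kapranov, Schiffmann and Vasserot (\cite{KSV12}) found that zeros of the Riemann zeta function give relations among Eisenstein series. The passage from $\mu$ to a cubic function in Section 4 is known as dimensional reduction (see \cite{D17}). The induction in that section is modeled on Franke's filtration (\cite{F98}), and its last step on M{\oe}glin's method of shortening a block of an Arthur parameter.

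Through the facts recalled in Section 2, our results depend on the endoscopic classification (\cite{Ar13}, \cite{Mk15}). They characterize orders of vanishing; they do not bound them, and they do not prove that any central value is nonzero.

Section 2 defines the Eisenstein series and the map $\mu$. Section 3 reduces the order of the pole to the lowest degree in an ideal of symmetric polynomials. Section 4 identifies this ideal and ends with the main theorem. Section 5 makes the answer explicit for the series of \cite{JZ14}.

\section{Eisenstein series and null cones}

In the even orthogonal case we assume that the space defining $G_0$ is neither zero nor a hyperbolic plane. All $L$-functions are complete.

\subsection{$L$-functions}
Let $\CA$ be the set of classes of irreducible cuspidal automorphic representations, not necessarily unitary, of all the groups $\GL_n(\BA_E)$. For $a\in\CA$, let $\Re a$ be the real number such that $a|\cdot|^{-\Re a}$ is unitary. Write $a^\vee$ for the contragredient, $a^*$ for the conjugate contragredient, and put $a^-=a|\cdot|^{-1}$. We call $a$ \emph{self-dual} if $a=a^*$.

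Let $\rho$ be $\Sym^2$ if $G_0$ is odd orthogonal, $\wedge^2$ if $G_0$ is even orthogonal or symplectic, and the Asai representation of sign $(-1)^{n_0}$ if $G_0$ is unitary in $n_0$ variables. Let $\rho'$ be the complementary representation, so that $L(s,a\times(a^*)^\vee)=L(s,a,\rho)L(s,a,\rho')$. We use the following facts, in which $a,b\in\CA$ are unitary.
\begin{enumerate}
\item[(A)] $L(s,a\times b^\vee)$ satisfies the usual functional equation and has no zero outside $0<\Re s<1$. Its poles are simple and lie at the points $it$ and $1+it$ with $a|\cdot|^{it}=b$ (\cite{JS81}, \cite{Sh81}, \cite{MW89}).
\item[(B)] $L(s,a,\rho)$ and $L(s,a,\rho')$ are holomorphic off the lines $\Re s=0,1$ and have no zero in $\Re s\geq1$ (\cite{G11}, \cite{GS15}). Hence for self-dual $a$ exactly one of them has a pole at $s=1$. Put $\kappa(a)=-1$ if it is the first, and $\kappa(a)=1$ otherwise.
\item[(C)] If $a,b$ are self-dual and $\kappa(a)=\kappa(b)$, then $L(s,a\times b^\vee)$ has root number $1$, and so has even order at $s=\frac12$ (\cite[Theorem 1.5.3]{Ar13}, \cite[Theorem 2.5.4]{Mk15}).
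\end{enumerate}
The parameter of $\sigma$ is a finite set $\Phi\subset\CA$ of self-dual representations with $\kappa=1$. The tensor product $L$-function occurring in the constant terms is $L(s,a\times\sigma)=\prod_{\varphi\in\Phi}L(s,a\times\varphi^\vee)$.

A \emph{string} is an orbit of $a\mapsto a^-$ in $\CA$. A string stable under $*$ contains $a$ or $a|\cdot|^{1/2}$ for a unique self-dual $a$, and we give $\kappa$ the value $\kappa(a)$ on the whole string. On all other strings we put $\kappa=1$.

For $a,b\in\CA$ define
$$
h(a,b)=\max\{0,\ \ord_{s=0}L(s,a\times b^\vee)\}.
$$
By (A), $h(a,b)=0$ unless $0<\Re a-\Re b<1$, and
\begin{equation}\label{hsym}
h(a,b)=h(b,a^-)=h(b^*,a^*).
\end{equation}

\subsection{Eisenstein series}
Let $\tau^{(1)},\dots,\tau^{(l)}$ be isobaric sums of unitary cuspidal representations. Let $G$ be the classical group of the same type as $G_0$ having a Levi subgroup $M$ that carries the representation
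\begin{equation}\label{datum}
\tau^{(1)}|\cdot|^{s_1}\otimes\cdots\otimes\tau^{(l)}|\cdot|^{s_l}\otimes\sigma .
\end{equation}
Let $E(\phi,\mathbf s)$ be the associated Eisenstein series, where $\phi$ is a standard section, finite under a maximal compact subgroup $K$ of $G(\BA)$. Fix a point $\mathbf s$ and a direction $\xi$ in $\BR^l$ with
$$
s_1>\cdots>s_l>0,\qquad \xi_1>\cdots>\xi_l>0.
$$
Taking $\mathbf s$ real loses nothing, since imaginary parts can be absorbed in the $\tau^{(i)}$. The \emph{order of the pole} is the least integer $d$ such that $t^dE(\phi,\mathbf s+t\xi)$ is holomorphic at $t=0$ for all $\phi$.

List the cuspidal summands of $\tau^{(1)}|\cdot|^{s_1},\dots,\tau^{(l)}|\cdot|^{s_l}$, in this order, as $a_1,\dots,a_k$, with equal ones adjacent. We regard $\xi$ as an element of $\BR^k$ by repeating its coordinates. For $x\in\BC^k$, let $E_0(f,x)$ be the cuspidal Eisenstein series induced from
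$$
a_1|\cdot|^{x_1}\otimes\cdots\otimes a_k|\cdot|^{x_k}\otimes\sigma .
$$
Its intertwining operators $M(w,x)$ are indexed by the group $W$ of signed permutations of $k$ letters. In the even orthogonal case, a sign change is accompanied, when necessary, by a reflection in the space of $G_0$. Let $W_1\subset W$ be the group of ordinary permutations fixing the sequence $(a_p)$, and put
$$
\Delta(x)=\prod_{p<q,\ a_p=a_q}(x_p-x_q),\qquad
\partial g(x)=\Delta(x)^{-1}\sum_{v\in W_1}\sgn(v)g(vx).
$$

For a simple transposition $v\in W_1$, the operator $M(v,x)$ is holomorphic near $0$ and equals $-1$ on the hyperplane fixed by $v$ (\cite[Proposition 6.3]{KS88}). So $R(v,x)=\sgn(v)M(v,x)$ is a cocycle on $W_1$, holomorphic near $0$, with $R(v,t\xi)=1$. On a finite sum of $K$-isotypic subspaces put
$$
f_x=|W_1|^{-1}\sum_{v\in W_1}R(v,x)^{-1}f .
$$
The map $f\mapsto f_x$ is invertible near $x=0$, and the cocycle relation gives
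\begin{equation}\label{fx}
M(v,x)f_x=\sgn(v)f_{vx}\quad(v\in W_1),\qquad f_{t\xi}=f .
\end{equation}
By the functional equation, $E_0(f_x,x)$ is alternating under $W_1$. The same holds for the corresponding series on $M$, which is holomorphic at $x=0$. Dividing the latter by $\Delta$ and putting $x=0$ gives the usual automorphic realization of the irreducible representation \eqref{datum}. This map is nonzero: the constant term contains $\partial(e^{\langle x,H\rangle}f_x)|_{x=0}$, where $H$ is the Harish-Chandra homomorphism, and the part of highest degree in $H$ is a nonzero multiple of $\Delta(H)f$. Thus, if $\phi$ corresponds to $f$, induction in stages gives
\begin{equation}\label{stages}
E(\phi,\mathbf s+t\xi)=\big[\Delta(x)^{-1}E_0(f_x,x)\big]_{x=t\xi}.
\end{equation}

Write $M(w,x)=r(w,x)N(w,x)$, with Langlands' normalizing factor $r(w,x)$. The normalized operators satisfy the cocycle relation and are compatible with induction in stages (\cite[Section 2.3]{Ar13}, \cite[Section 3.3]{Mk15}).

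\begin{lem}\label{local}
For every $w\in W$, the operator $N(w,x)$ is holomorphic at $x=0$, and $N(w,0)\ne0$.
\end{lem}

\begin{proof}
We argue at one place at a time, as in \cite[Appendix B]{JZ20}. The local component of $a_p$ is fully induced from twists $\delta|\cdot|^u$ of discrete series with $|u-\Re a_p|<\frac12$. The local component of $\sigma$ is the Langlands quotient of a standard module with exponents less than $\frac12$. Every standard module with exponents less than $\frac12$ has generic parameter and is irreducible (\cite{Hi16}, \cite{SpV80}; see \cite[Proposition B.1]{JZ20}). So our operators act on representations induced from twists of discrete series and from a tempered representation $\sigma_0$.

The rank-one operator exchanging $\delta|\cdot|^u$ and $\delta'|\cdot|^{u'}$ is holomorphic for $\Re(u-u')>-1$ (\cite[I.6.3]{MW89}). The one attached to $\delta|\cdot|^u\otimes\sigma_0$ is holomorphic and nonzero for $\Re u\ge0$. It is invertible for $0\le\Re u<\frac12$, by unitarity and the irreducibility just recalled, and hence is holomorphic for $\Re u>-\frac12$. All rank-one factors of $N(w,x)$ lie in these ranges. So do those of $N(w_0w^{-1},wx)$, where $w_0$ is the longest element of $W$. This proves holomorphy, and reduces the nonvanishing to $w=w_0$.

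Pass to a Weyl conjugate of the local datum with dominant exponents. The normalized operator for the longest Weyl element is nonzero there, by the Langlands classification. It is the composite of an operator starting at dominant exponents, of $N(w_0,0)$, and of an operator ending at antidominant exponents. The first and the last are holomorphic, so $N(w_0,0)\neq0$.
\end{proof}

\subsection{The null cone}
We first turn the numbers $h(a,b)$ into vector spaces.

\begin{lem}\label{H}
There are complex vector spaces $H_{a,b}$ of dimension $h(a,b)$, perfect pairings $(\ ,\ ):H_{a,b}\times H_{b,a^-}\to\BC$, and isomorphisms $\iota:H_{a,b}\to H_{b^*,a^*}$ such that
\begin{equation}\label{iota}
\iota^2=\kappa(a)\kappa(b)\ \text{ on }H_{a,b},\qquad (\iota\omega',\iota\omega)=-(\omega,\omega').
\end{equation}
On each $H_{a,a^*}$ the involution $\iota$ may be prescribed arbitrarily.
\end{lem}

\begin{proof}
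The orbits of $(a,b)\mapsto(b,a^-)$ are copies of $\BZ$. Along each orbit place a space and its dual alternately, which is possible by \eqref{hsym}. The second relation in \eqref{iota} determines $\iota$ along an orbit from its value at one pair. It also shows that $\iota^2$ preserves the pairings, so the first relation need only be checked at one pair.

If $(a,b)\mapsto(b^*,a^*)$ exchanges two orbits, choose $\iota$ on one of them and define it on the other by the first relation. Otherwise it acts on the orbit as a reflection of $\BZ$. If the reflection fixes a pair $(a,a^*)$, choose any involution there. If it exchanges the neighbors $(a,b)$ and $(b,a^-)$, then $b$ and $a|\cdot|^{-1/2}$ are self-dual. In this case the first relation says that the form
\begin{equation}\label{beta}
\beta(\omega,\omega_1)=(\omega,\iota\omega_1)
\end{equation}
on $H_{a,b}$ is symmetric if $\kappa(a)\neq\kappa(b)$ and alternating if $\kappa(a)=\kappa(b)$. By (C), a nondegenerate form of this kind exists.
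\end{proof}

For $\Re a>0$, let $U_a$ be the space with basis $\{p:a_p=a\}$, and let $U_{a^*}$ be its dual. Put $U_\varphi=\BC$ for $\varphi\in\Phi$, and $U_a=0$ for the other $a$ with $\Re a=0$. On $\CU=\bigoplus_aU_a$ take the bilinear form that pairs $U_a$ perfectly with $U_{a^*}$ and satisfies $\langle u,u'\rangle=\kappa(a)\langle u',u\rangle$ for $u\in U_a$. Define adjoints by $\langle Xu,u'\rangle=\langle u,X^\dagger u'\rangle$. The group
$$
J=\prod_{\Re a>0}\GL(U_a)
$$
acts on $\CU$ by isometries, trivially on the lines $U_\varphi$. Its diagonal torus $T$ has Lie algebra $\BC^k$, with coordinates $x_p$, and its Weyl group is $W_1$.

By \eqref{iota}, $\theta=\dagger\otimes\iota$ is an involution of $\widetilde V=\bigoplus_{a,b}\Hom(U_b,U_a)\otimes H_{a,b}$. Define
$$
V_1=\widetilde V^{\theta},\qquad
V_2=\Big\{Z\in\bigoplus_a\Hom(U_{a^-},U_a):\ Z^\dagger=-Z\Big\}.
$$
For $0<\Re a<\frac12$, we choose $\iota$ on $H_{a,a^*}$ so that the $(a,a^*)$-component of $V_1$ consists of $\ord_{s=0}L(s,a,\rho)$ copies of $\Sym^2U_a$ and $\ord_{s=0}L(s,a,\rho')$ copies of $\wedge^2U_a$. These numbers are nonnegative by (B). For $X=(X_{a,b})\in\widetilde V$ put
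$$
\mu(X)=\sum_{a,b}(X_{a,b},X_{b,a^-}),
$$
where the linear maps are composed and the spaces $H$ are paired. By \eqref{iota}, $\mu(\theta X)=-\mu(X)^\dagger$. Hence $\mu:V_1\to V_2$ is a $J$-equivariant quadratic map. The \emph{null cone} is
$$
\CN=\mu^{-1}(0)\subset V_1 .
$$

The weights of $T$ on $V_1$ and $V_2$ are among $x_p\pm x_q$ with $p<q$, $x_p$ and $2x_p$. Attach to these four kinds of linear forms $\alpha$ the functions
\begin{equation}\label{four}
L(\alpha,a_p\times a_q^\vee),\quad L(\alpha,a_p\times(a_q^*)^\vee),\quad L(\alpha,a_p\times\sigma),\quad L(\alpha,a_p,\rho),
\end{equation}
for $\alpha=x_p-x_q$, $x_p+x_q$, $x_p$, $2x_p$ respectively. If $\alpha(\xi)=0$, then $\alpha$ occurs in neither space. If $\alpha(\xi)>0$, then by construction its multiplicity in $V_1$ is the order of the zero, and its multiplicity in $V_2$ the order of the pole, of the attached function at $\alpha=0$.

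\section{Calculation of the constant terms}

For a representation $V$ of $T$, let $\eu(V)\in\BC[x]$ be the product of its weights. Given a cocharacter $\nu$ of $T$, we write $V^{>0}$, $V^0$, $V^{\geq0}$ and so on for the sums of the weight spaces on which $\nu$ has the indicated sign. Call $\nu$ \emph{regular} if no $x_p$ and no $x_p\pm x_q$ $(p\neq q)$ vanishes on it. For regular $\nu$ put
$$
P_\nu=\eu(V_1^{<0})\,\eu(V_2^{>0}),
$$
and define the graded ideal
$$
\Fa=\sum_{\nu\ \mathrm{regular}}\partial\big(P_\nu\,\BC[x]\big)\subset\BC[x]^{W_1}.
$$
Taking $\nu$ dominant shows that $\Fa$ contains $\eu(V_2)$, which is nonzero at $\xi$.

\begin{prop}\label{ct}
Let $c$ be the least degree of a homogeneous element of $\Fa$ that does not vanish at $\xi$. Then the order of the pole is $\dim V_2-c$.
\end{prop}

\begin{proof}
Up to exponential factors, $r(w,x)$ is the product of the quotients $L(\alpha)/L(1+\alpha)$ of the functions \eqref{four}, over those $\alpha$ that $w$ makes negative. If $\alpha(\xi)=0$, the quotient is holomorphic and nonzero at $0$ by (A). If $\alpha(\xi)>0$, the same is true of the denominator, by (A) and (B). Choose a regular $\nu$ with $w\nu$ dominant, and write $P_w=P_\nu$. Lemma \ref{local} gives
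$$
M(w,x)f_x=\frac{\eu(V_1^{<0})}{\eu(V_2^{<0})}A_w(x)f=\frac{P_w(x)}{\eu(V_2)}A_w(x)f,
$$
where $A_w$ is holomorphic at $0$ and $A_w(0)\neq0$.

The constant terms of $E_0(f_x,x)$ along the associate parabolic subgroups are sums of the terms $e^{\langle wx,H\rangle}M(w,x)f_x$. By \eqref{fx}, the terms of one coset $wW_1$ contribute
\begin{equation}\label{coset}
\eu(V_2)^{-1}\,\partial\big(P_w(x)\,e^{\langle wx,H\rangle}A_w(x)f\big)
\end{equation}
to a constant term of $\Delta^{-1}E_0(f_x,x)$. A cuspidal Eisenstein series has the same singularities as these constant terms, and a Laurent coefficient vanishes if all these constant terms do (\cite[I.3.4, I.4.10, IV.1.9]{MW95}). Since all $\Re a_p$ are positive, different cosets give different cuspidal representations of the Levi subgroups at $x=0$, so their Laurent coefficients cannot cancel. By \eqref{stages}, the order of the pole is therefore the largest order of a pole of \eqref{coset} on the line $x=t\xi$.

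Fix $w$. If $\partial(P_wg)(\xi)=0$ for all polynomials $g$, then \eqref{coset} vanishes on this line. Otherwise let $j$ be the least degree of a homogeneous $g$ with $\partial(P_wg)(\xi)\ne0$, and put $c_w=j+\deg P_w-\deg\Delta$. Expanding in homogeneous components, we see that \eqref{coset} is $O(t^{c_w-\dim V_2})$ on the line. The coefficient of this power of $t$ is a polynomial in $H$, whose part of degree $j$ is a nonzero constant times
$$
\partial\big(P_w(x)\langle wx,H\rangle^j\big)(\xi)\cdot A_w(0)f .
$$
The $j$-th powers of linear forms span the forms of degree $j$, so this is nonzero for suitable $H$ and $f$. Finally, $c=\min_wc_w$.
\end{proof}

\section{Cohomology of the null cone and the order of the pole}

We now show that $\Fa$ consists exactly of the classes in $H_J^*(V_1)=\BC[x]^{W_1}$ that are supported on $\CN$. Cohomology has complex coefficients.

\subsection{Induced classes}
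If an algebraic group $C$ acts on a smooth variety $S$ and preserves a regular function $Q$, put
$$
\CH_C(S,Q)=H_C^*\big(S,\{\Re Q>0\}\big).
$$
This is the equivariant Borel--Moore homology of the closed set $\{\Re Q\le0\}$. So it has pull-backs and proper push-forwards for maps compatible with $Q$, and Gysin sequences for smooth closed subvarieties.

The trace form identifies the dual of $V_2$ with
$$
Y=\Big\{y\in\bigoplus_a\Hom(U_a,U_{a^-}):\ y^\dagger=-y\Big\}.
$$
On $\BV=V_1\oplus Y$ consider the invariant function $Q(X,y)=\tr(y\mu(X))$, and put $\CH=\CH_J(\BV,Q)$. The set $\{\Re Q>0\}$ is a bundle of half-spaces over $V_1\setminus\CN$. Hence
\begin{equation}\label{dimred}
\CH=H_J^*(V_1,V_1\setminus\CN),
\end{equation}
compatibly with the maps from both sides to $\BC[x]^{W_1}$ that forget supports.

A cocharacter $\nu$ of $T$ defines a parabolic subgroup $P=J^{\geq0}$ with Levi factor $J^0$, the centralizer of $\nu$. On $\BV^{\ge0}$ the function $Q$ is pulled back from $\BV^0$. Pulling back along $\BV^{\geq0}\to\BV^0$ and pushing forward along the proper map $J\times^P\BV^{\geq0}\to\BV$ defines
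$$
\Ind_\nu:\CH_{J^0}(\BV^0,Q)\longrightarrow\CH .
$$
For regular $\nu$ the source is $\BC[x]$. Call a class \emph{elementary} if it is a sum of classes $\Ind_\nu g$ with $\nu$ regular. By the localization formula on $J/P$, the image of $\Ind_\nu g$ in $\BC[x]^{W_1}$ is
$$
\pm\partial\big(g\cdot\eu(\BV^{<0})\big)=\pm\partial(P_\nu g).
$$
So $\Fa$ is the image of the space of elementary classes. Elementary classes are defined in the same way for $(J^0,\BV^0)$. Every $\Ind_\nu$ preserves them, since $\Ind_\nu\circ\Ind_{\nu'}=\Ind_{n\nu+\nu'}$ for large $n$.

In general $\CH$ contains classes that are not elementary, and a finite group of symmetries accounts for them. Let $\eta\in\CA$ be self-dual with $\kappa(\eta)=-1$, and let $\varphi\in\Phi$. Put $r(\eta,\varphi)=h(\eta|\cdot|^{1/2},\varphi)$, and call $\eta$ and $\varphi$ \emph{linked} if $r(\eta,\varphi)>0$. For a linked pair, choose a reflection $\gamma_{\eta,\varphi}$ of $H_{\eta|\cdot|^{1/2},\varphi}$ for the symmetric form \eqref{beta}. Extend it along the orbit in Lemma \ref{H} so as to preserve the pairings, and by the identity on the other orbits. It commutes with $\iota$, and has determinant $-1$ on each space of its orbit.

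These elements generate a finite group $\Gamma$ of automorphisms of $V_1$ that commute with $J$ and preserve $\mu$. It acts on all the groups $\CH$ below, compatibly with all the maps, and it acts trivially on $\BC[x]^{W_1}$ and on elementary classes.

\subsection{Leading terms along orbits}
For $y\in Y$, let $O_y$ be its $J$-orbit and $J_y$ its stabilizer. Let $Q_y$ be the quadratic form $Q(\cdot,y)$ on $V_1$, and put
$$
\CH_y=\CH_{J_y}(V_1,Q_y)=\CH_J(V_1\times O_y,Q).
$$
The orbit $O_y$ is closed in the open set $\Omega_y=Y\setminus(\overline{O_y}\setminus O_y)$. We say that a class in $\CH$ has \emph{leading term} $\zeta\in\CH_y$ if its restriction to $V_1\times\Omega_y$ is the push-forward of $\zeta$. If $O_y$ is open, the leading term is simply the restriction.

\begin{lem}\label{quad}
Let $q$ be a quadratic form on a vector space $V$.
\begin{enumerate}
\item If $q$ is nondegenerate, the nonequivariant group $\CH(V,q)$ is a line in degree $\dim V$, on which $\mathrm O(q)$ acts by the determinant.
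\item Let $V'\subset V$ be a subspace with $V'^\perp\subset V'$, and let $C$ preserve $V'$ and $q$. Then push-forward is an isomorphism $\CH_C(V',q)\to\CH_C(V,q)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the set $\{\Re q>0\}$ retracts onto the unit sphere of a positive definite real form of $V$. In (2), $q$ vanishes on $V'^\perp$, and $V'^{\perp\perp}=V'$. So for $X\notin V'$, $q$ is a nonconstant affine function on $X+V'^\perp$. Both $V\setminus V'$ and its intersection with $\{\Re q>0\}$ are therefore bundles with convex fibers over $(V\setminus V')/V'^\perp$. Hence $\CH_C(V\setminus V',q)=0$, and the Gysin sequence applies.
\end{proof}

\begin{lem}\label{lead}
Let $\nu$ be a cocharacter of $T$, let $P=J^{\ge0}$, and let $y\in Y^{\geq0}$ have component $y^0$ in $Y^0$. Assume that
\begin{enumerate}
\item[(a)] $Py$ is dense in $Y^{\geq0}$;
\item[(b)] $J_y/P_y$ is projective, where $P_y=P\cap J_y$;
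\item[(c)] $V_1^{\geq0}$ contains its orthogonal complement for $Q_y$.
\end{enumerate}
Given $\gamma\in\CH_{J^0}(\BV^0,Q)$, restrict it to $V_1^0\times\{y^0\}$, pull it back to $V_1^{\geq0}$, and apply Lemma \ref{quad}(2), obtaining $\zeta\in\CH_{P_y}(V_1,Q_y)$. Then $\Ind_\nu\gamma$ has leading term $p_*\zeta$, where $p_*:\CH_{P_y}(V_1,Q_y)\to\CH_y$ is integration over $J_y/P_y$. The map $p_*$ is surjective.
\end{lem}

\begin{proof}
By (a), the proper map $J\times^PY^{\geq0}\to Y$ has image $\overline{O_y}$, and the preimage of $O_y$ contains $J/P_y$ as a dense open subset. By (b) this subset is proper over $O_y$, so it is the whole preimage. Over $\Omega_y$, the map defining $\Ind_\nu$ is thus the composite
$$
J\times^{P_y}V_1^{\geq0}\to J\times^{P_y}V_1\to V_1\times O_y\to V_1\times\Omega_y .
$$
This proves the first assertion. The second follows from the projection formula, applied to the Euler class of the tangent bundle along $J_y/P_y$: this variety is a finite union of flag varieties, so its Euler characteristic is positive.
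\end{proof}

We next describe the orbits. Let $D$ act on $U_a$ by $\Re a$. The skew-adjoint endomorphisms of $\CU$ that preserve each string form a product of classical Lie algebras. In the grading by $D$, its pieces of degrees $-1,0,1$ are $Y$, $\Lie J$ and $V_2$. So $Y$ has finitely many $J$-orbits, and each $y\in Y$ belongs to an $\mathfrak{sl}_2$-triple $(y^+,\mathsf h,y)$ with $y^+\in V_2$, $\mathsf h\in\Lie J$ and $[\mathsf h,y]=-2y$ (the zero triple if $y=0$). The centralizer $C$ of the triple in $J$ is a Levi factor of $J_y$. Put
$$
z=D-\tfrac12\mathsf h .
$$
This is a central element of $\Lie C$ with real eigenvalues.

Under the triple, $\CU$ is a direct sum of \emph{segments}, that is, Jordan blocks of $y$ with one basis vector in each of several consecutive members of a string. On a segment, $z$ is the midpoint of its exponents. For self-dual $\eta$, write $\eta[n]$ for the segment running from $\eta|\cdot|^{(n-1)/2}$ down to $\eta|\cdot|^{(1-n)/2}$. These are the self-dual segments, and the multiplicity space of $\eta[n]$ carries a nondegenerate form of sign $(-1)^{n-1}\kappa(\eta)$.

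The part of $\CU$ of exponent zero is $\bigoplus_\Phi U_\varphi$. So the self-dual segments of odd length are exactly one segment $\varphi[n_\varphi]$ for each $\varphi\in\Phi$. The group $C$ is the product of the isometry groups of the multiplicity spaces of the self-dual segments of even length, and of one general linear group for each pair of distinct, mutually dual segments.

\begin{lem}\label{weights}
The eigenvalues of $z$ are positive on the radical of $Q_y$ and on the Lie algebra of the unipotent radical of $J_y$. They are negative on $Y/[\Lie J,y]$.
\end{lem}

\begin{proof}
The endomorphisms of $\CU$ commuting with $y$ have $\mathsf h$-weights at most $0$. So those of degree $\delta$ for $D$ have $z$-weights at least $\delta$, with equality only on the centralizer of the triple. The case $\delta=0$ gives the assertion on $J_y$. The case $\delta=1$ gives the last assertion, because $Y/[\Lie J,y]$ is dual to the centralizer of $y$ in $V_2$.

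The form $\tr(y\mu(X))$ on $\widetilde V$ is $\theta$-invariant, so its radical contains that of $Q_y$. Polarizing against the component $(b,a^-)$, we see that an element $X$ of the radical satisfies
$$
yX_{a,b}+X_{a^-,b^-}\,y=0\quad\text{in }\Hom(U_b,U_{a^-})\otimes H_{b,a^-}^\vee .
$$
Both $H_{a,b}$ and $H_{a^-,b^-}$ are dual to $H_{b,a^-}$. Identify them by the negative of the resulting isomorphism. Then the sum of the components of $X$ at $(a|\cdot|^j,b|\cdot|^j)$, $j\in\BZ$, is an element of $\End(\CU)\otimes H_{a,b}$ commuting with $y$. Its degree is $\Re a-\Re b>0$.
\end{proof}

\subsection{Generation by elementary classes}

\begin{prop}\label{gen}
For every $y\in Y$, each element of $\CH_y^\Gamma$ is the leading term of an elementary class.
\end{prop}

\begin{proof}
We keep $\Phi$, the spaces $H_{a,b}$ and the reflections fixed, and use induction on $\dim\CU$. If $J$ is trivial, there is nothing to prove. Conjugating $y$, we may assume that $T$ contains a maximal torus $T_C$ of $C$.

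\smallskip
{\bf Case (1): $T_C\neq1$.}
Choose a cocharacter $\nu$ of $T_C$ that is nonzero on each nonzero weight of $T_C$ in $\End(\CU)$, and that has the sign of $z$ on those weights which do not vanish at $z$. Since $\nu$ fixes $y$, Lemma \ref{weights} gives $[\Lie P,y]=Y^{\geq0}$, which is (a). It also shows that $P_y$ contains the unipotent radical of $J_y$. As $P_y$ contains a Borel subgroup of $C$, we get (b). The form $Q_y$ pairs opposite weights of $\nu$, and its radical lies in $V_1^{>0}$, which gives (c).

The group $P_y$ is an extension of $J^0_y$ by a unipotent group. So Lemma \ref{lead} gives a $\Gamma$-equivariant surjection $\CH_{J^0_y}(V_1^0,Q_y)\to\CH_y$. It suffices to show that every $\Gamma$-invariant element of the source is the restriction of an elementary class for $(J^0,\BV^0)$.

Each nonzero weight space of $T_C$ in $\CU$ is a single segment. The zero weight space $\CU'$ is a smaller space of the same kind as $\CU$, with data $J',V_1',Y',y'$. Exponents within a segment differ by integers. Hence
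$$
J^0=T_1\times J',\qquad V_1^0=V_1',\qquad Y^0=Y_1\oplus Y' .
$$
Here $T_1$ is the torus scaling the basis vectors of the other segments, and $Y_1$ is spanned by the arrows between their consecutive basis vectors. The weights of $T_1$ on $Y_1$ are linearly independent, so some cocharacter makes them all positive. It follows that the product of any class in $H^*_{T_1}(\mathrm{pt})$ with an elementary class for $\CU'$ is elementary. Now
$$
\CH_{J_y^0}(V_1^0,Q_y)=H^*_{(T_1)_y}(\mathrm{pt})\otimes\CH_{y'} .
$$
Restriction from $T_1$ is surjective onto the first factor, and the induction hypothesis applies to the second. The orbit of $y'$ is open by Lemma \ref{weights}, as $z=0$ on $\CU'$, so leading terms at $y'$ are restrictions.

\smallskip
{\bf Case (2): $T_C=1$.}
Now $\CU$ is a sum of distinct self-dual segments, and those of even length have $\kappa=-1$. Also $z=0$. By Lemma \ref{weights}, $O_y$ is open, $J_y$ is finite, and $Q_y$ is nondegenerate. By Lemma \ref{quad}(1), we may assume that $J_y$ and $\Gamma$ act on $V_1$ with determinant $1$, since otherwise $\CH_y^\Gamma=0$. It then suffices to find one elementary class with nonzero restriction at $y$.

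All exponents lie in $\frac12\BZ$, so
$$
V_1\cong\bigoplus_{\eta,\varphi}\ \bigoplus_{j\in\BZ}\Hom\big(U_{\varphi|\cdot|^j},U_{\eta|\cdot|^{j+1/2}}\big)\otimes\BC^{r(\eta,\varphi)}.
$$
An even segment $\eta[n]$ and the segment $\varphi[n_\varphi]$ contribute for $\min(n,n_\varphi)$ values of $j$. This number is odd exactly when $n>n_\varphi$. Therefore
\begin{equation}\label{signs}
\begin{aligned}
\det(\gamma_{\eta,\varphi})&=(-1)^{\#\{\text{even segments }\eta[n]\text{ with }n>n_\varphi\}},\\
\det(-1\text{ on one segment }\eta[n])&=\prod_{\varphi:\ n_\varphi<n}(-1)^{r(\eta,\varphi)} .
\end{aligned}
\end{equation}
These formulas remain valid if even segments are repeated.

If there are even segments, choose one, $\eta[n]$, of greatest length. Then
\begin{equation}\label{nolink}
\text{no $\varphi$ linked to $\eta$ has $n_\varphi=n-1$,}
\end{equation}
for otherwise $\det(\gamma_{\eta,\varphi})=-1$. If there are no even segments, then $V_1=0$, and we choose any segment of length $n\geq3$.

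Let $u\in U_a$ be the top vector of the chosen segment. Let $\nu$ have weight $-1$ on $u$, weight $1$ on the bottom vector, and weight $0$ on all other basis vectors of all segments. After conjugation, $\nu$ is a cocharacter of $T$. Then $J^0=\GL_1\times J'$ and $\BV^0=\BV'$, where the primed data belong to the space $\CU'$ obtained by deleting these two vectors. The element $y'=y^0$ has the same segments as $y$, except that the chosen one now has length $n-2$.

We check the hypotheses of Lemma \ref{lead}. Only one segment has its top in $U_a$, so $y(\CU)\cap U_a$ is the hyperplane $U'_a$. The group $P$ is the stabilizer of this hyperplane, and $Y^{\geq0}$ consists of the $y_1\in Y$ with $y_1(\CU)\cap U_a\subset U_a'$. Hence $J_y\subset P$ and $O_y\cap Y^{\ge0}=Py$. This gives (a) and (b).

For (c) we may assume that the chosen segment is even. The space $V_1^{>0}$ consists of the maps out of $u$, and $V_1^{<0}$ of the maps into $u$, together with their images under $\theta$. So, by \eqref{nolink},
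$$
\dim V_1^{<0}-\dim V_1^{>0}=\sum_\varphi r(\eta,\varphi)\big(\dim U_{\varphi|\cdot|^{n/2-1}}-\dim U_{\varphi|\cdot|^{n/2}}\big)=0 .
$$
Since $y\in Y^{\geq0}$, the space $V_1^{>0}$ is orthogonal to $V_1^{\geq0}$. As $Q_y$ is nondegenerate, it is the whole orthogonal complement, which gives (c).

The segments of $y'$ are self-dual, so its orbit is open and $Q_{y'}$ is nondegenerate. Its stabilizer is a product of orthogonal groups, whose component groups are generated by sign changes of single even segments. By \eqref{nolink}, the shortening changes none of the signs \eqref{signs}. So $J'_{y'}$ and $\Gamma$ act on $V_1'$ with determinant $1$. A generator of the line $\CH(V_1',Q_{y'})$ therefore lifts, in the lowest degree, to a class in $\CH_{y'}^\Gamma$. By induction this class is the restriction of an elementary class $\gamma'$. By Lemma \ref{lead}, with $P_y=J_y$, the elementary class $\Ind_\nu\gamma'$ restricts to a generator of $\CH(V_1,Q_y)$.
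\end{proof}

\begin{cor}\label{ideal}
The ideal $\Fa$ is the image of $H_J^*(V_1,V_1\setminus\CN)$ in $\BC[x]^{W_1}$.
\end{cor}

\begin{proof}
Number the orbits $O_1,O_2,\dots$ in $Y$ by decreasing dimension, so that $Y_i=O_1\cup\dots\cup O_i$ is open. Suppose that $\gamma\in\CH^\Gamma$ vanishes over $Y_{i-1}$. By the Gysin sequence, its restriction over $Y_i$ is the push-forward of a class on $V_1\times O_i$, which we may average over $\Gamma$. By Proposition \ref{gen}, we can subtract an elementary class from $\gamma$ so that it vanishes over $Y_i$. Hence every element of $\CH^\Gamma$ is elementary. Since $\Gamma$ acts trivially on $\BC[x]^{W_1}$, the spaces $\CH$ and $\CH^\Gamma$ have the same image there. Now use \eqref{dimred}.
\end{proof}

\begin{thm}[Main]\label{main}
Let $\sigma$ be an irreducible cuspidal automorphic representation of $G_0(\BA)$ with generic Arthur parameter, and let $\tau^{(1)},\dots,\tau^{(l)}$ be isobaric sums of unitary cuspidal representations. Let $s_1>\dots>s_l>0$, and let $\mu:V_1\to V_2$ be the quadratic map attached to \eqref{datum} in Section 2.3. Then for every direction $\xi_1>\dots>\xi_l>0$, the order of the pole of $E(\phi,\mathbf s+t\xi)$ at $t=0$ is
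$$
\dim V_2-\codim_{V_1}\mu^{-1}(0).
$$
In particular, there is no pole if and only if the components of $\mu$ form a regular sequence.
\end{thm}

\begin{proof}
Put $c=\codim_{V_1}\CN$. The group $H_J^i(V_1,V_1\setminus\CN)$ vanishes for $i<2c$. By Corollary \ref{ideal}, $\Fa$ has no nonzero element of degree less than $c$, and it contains the class $[Z]$ of an irreducible component $Z\subset\CN$ of codimension $c$. Degenerating $Z$ to a union of coordinate subspaces shows that $[Z]$ is a nonempty sum of products of $c$ weights of $V_1$ (\cite[Chapter 8]{MS05}). All these weights are positive at $\xi$, so $[Z](\xi)>0$. Proposition \ref{ct} finishes the proof.
\end{proof}

\section{Explicit calculation for maximal parabolic subgroups}

Take $l=1$ and $\tau$ as in \eqref{tau}, and recall that $r_i=\ord_{s=1/2}L(s,\tau_i\times\sigma)$. Let $I^-$ and $I^+$ be the sets of $i$ for which $\tau_i$ is self-dual and $L(s,\tau_i,\rho)$ does, respectively does not, have a pole at $s=1$. For $i\in I^+$, the number $r_i$ is even by (C). Let $I^0$ be the set of unordered pairs $\{i,j\}$ with $i\ne j$ and $\tau_j=\tau_i^*$. For such a pair, $r_i=r_j$ by \eqref{hsym}. Put $\mathsf T(n)=n(n+1)/2$ for $n\geq0$ and $\mathsf T(n)=0$ for $n<0$, and
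$$
\mathsf B(k,k',r)=\max\big\{bb':\ 0\le b\le k,\ 0\le b'\le k',\ b+b'=\max(0,k+k'-r)\big\},
$$
where $b$ and $b'$ are integers.

\begin{thm}\label{max}
The order of the pole of $E(\phi_{\tau\otimes\sigma},s)$ at $s=\frac12$ is
$$
\sum_{i\in I^-}\mathsf T\Big(k_i-\Big\lceil\frac{r_i}2\Big\rceil\Big)+\sum_{i\in I^+}\mathsf T\Big(k_i-1-\frac{r_i}2\Big)+\sum_{\{i,j\}\in I^0}\mathsf B(k_i,k_j,r_i).
$$
The order at $s=1$ is $\sum_{\tau_i\in\Phi}k_i$. There is no other pole with $s>0$.
\end{thm}

\begin{proof}
If $s\neq\frac12,1$, then $V_2=0$. If $s=1$, then $V_1=0$ and $\dim V_2=\sum_{\tau_i\in\Phi}k_i$.

Let $s=\frac12$, and put $H_i=\bigoplus_\varphi H_{\tau_i|\cdot|^{1/2},\varphi}$, a space of dimension $r_i$. Then $V_1=\bigoplus_iH_i^{k_i}$. The pairing $(\omega,\iota\omega')$ is a nondegenerate symmetric form on $H_i$ for $i\in I^-$, a symplectic form for $i\in I^+$, and a duality between $H_i$ and $H_j$ for $\{i,j\}\in I^0$. The map $\mu$ takes Gram matrices. So $\CN$ is a product, and we compute the excess dimension of each factor. The remaining indices impose no equation and contribute $0$.

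For $i\in I^-$, drop the subscript. The $k$-tuples spanning an isotropic subspace of dimension $w\leq\min(k,r/2)$ form a stratum of dimension $kw+w(r-w)-w(w+1)/2$. This increases with $w$, and it exceeds the expected dimension $kr-k(k+1)/2$ by
$$
\tfrac12(k-w)(k+3w+1-2r).
$$
At $w=\min(k,\lfloor r/2\rfloor)$ this is $\mathsf T(k-\lceil r/2\rceil)$.

For $i\in I^+$, the stratum has dimension $kw+w(r-w)-w(w-1)/2$, again increasing with $w$. It exceeds $kr-k(k-1)/2$ by $\frac12(k-w)(k+3w-1-2r)$. At $w=\min(k,r/2)$ this is $\mathsf T(k-1-r/2)$.

For a pair in $I^0$, with multiplicities $k$ and $k'$, consider the tuples spanning mutually orthogonal subspaces of dimensions $w=k-b$ and $w'=k'-b'$. They form a stratum of dimension $kw+k'w'+w(r-w)+w'(r-w-w')$. It exceeds $(k+k')r-kk'$ by
$$
bb'-(r-w-w')(b+b').
$$
This increases whenever $w$ or $w'$ can be increased. So the maximum is attained where $w+w'=\min(r,k+k')$, and it equals $\mathsf B(k,k',r)$. Now apply Theorem \ref{main}.
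\end{proof}

Replacing $\tau$ by $\tau|\cdot|^{it}$ gives all poles in $\Re s>0$.

\begin{cor}\label{tower}
Let $\tau_1$ be a self-dual cuspidal representation such that $L(s,\tau_1,\rho)$ has a pole at $s=1$. There is a least $k$ for which the Eisenstein series induced from $\tau_1^{\boxplus k}$ and $\sigma$ has a pole at $s=\frac12$. That pole is simple, and
$$
\ord_{s=\frac12}L(s,\tau_1\times\sigma)=
\begin{cases}2k-2&\text{if the root number is }1,\\ 2k-3&\text{if the root number is }-1.\end{cases}
$$
\end{cor}

\begin{proof}
By Theorem \ref{max}, $k=\lceil r_1/2\rceil+1$ and the order is $\mathsf T(1)=1$. The root number is $(-1)^{r_1}$.
\end{proof}

For example, let $\tau_1$ be attached to an elliptic curve over $\BQ$, and let $G_0=\Sp_0$. Then the curve has analytic rank at most $2k-2$ if and only if the Siegel Eisenstein series on $\Sp_{4k}$ induced from $\tau_1^{\boxplus k}$ has a pole at $s=\frac12$.

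\section{Final Remark}

The global zeta integrals of \cite{JZ14} are convergent periods of $E(\phi_{\tau\otimes\sigma},s)$. For $\sigma$ as above, Theorem \ref{max} therefore bounds the orders of all their poles in $\Re s>0$.

The spaces $H_{a,b}$ were introduced by hand, with the orders of vanishing as their dimensions. We have not identified them with any arithmetic objects. In the motivic case one expects the central ones to be Chow groups or Selmer groups, and the symmetric form \eqref{beta} to be the height pairing. A construction of the null cone from such groups that still computed the order of the pole would, by Corollary \ref{tower}, tie their ranks to the analytic ranks.

\end{document}
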